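# Landau's criterion for the weakly interacting Bose gas at high density

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the lowest excitation energy at total momentum $P$ of a 3D Bose gas with a smooth, finite range, positive definite interaction is bounded above and below by multiples of $|P|$, for momenta up to the inverse healing length. Both slopes are of the order of Bogoliubov's speed of sound. The coupling is weak and the density is high, but both stay fixed as the volume grows. In particular, Landau's criterion for superfluidity holds in the thermodynamic limit on every bounded set of momenta.

## I. INTRODUCTION

Let $N$ bosons move on a three dimensional torus of side $L$, at density $\rho=N/L^3$. In units $\hbar=2m=1$, their Hamiltonian is
$$H_N=-\sum_{i=1}^N\Delta_i+\sum_{i<j}v(x_i-x_j),\qquad v(x)=\frac{a_0}{R_0^3}V(x/R_0),\tag{1.1}$$
with $v$ periodized. The function $V$ is fixed, smooth, radial and compactly supported, with $\hat V\ge0$ and $\int V=8\pi$. Thus $a_0$ is the scattering length in the Born approximation. Let $E_0$ be the ground state energy. For $P\in(2\pi/L)\mathbb Z^3$, let $\varepsilon(P)$ be the lowest eigenvalue of $H_N-E_0$ at total momentum $P$.

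Bogoliubov's theory [1] predicts independent excitations of energy $\sqrt{k^4+2\rho\hat v(k)k^2}$. Hence $\varepsilon(P)$ should be of order $\sqrt{\rho a_0}\,|P|$ for small $P$, uniformly in $L$. A linear lower bound of this kind is Landau's criterion for superfluidity [2], which the theory was designed to explain. It fails for the ideal gas, where $\varepsilon(P)=O(|P|/L)$ for bounded $P$.

Giuliani and Seiringer [3] confirmed Bogoliubov's prediction for the *ground state energy* in the thermodynamic limit. They treated an exponential potential in the regime $a_0/R_0\sim Y^{1/2-d}$, with $Y=\rho a_0^3\to0$ and $d$ small. The Lee–Huang–Yang formula has since been proved for dilute gases [4–6], and a proof of Bose–Einstein condensation has been announced [7].

The prediction for the *excitations* was proved by Seiringer [8] in a fixed volume. Dereziński and Napiórkowski [9] allowed volumes growing like a small power of the density, and the Gross–Pitaevskii and nearby regimes were treated in [10, 11]. In all of these results the size of the box is tied to the small parameter. In the thermodynamic limit there are perturbative computations [12] and the conjectures of Cornean, Dereziński and Ziń [13]. To our knowledge, it was not known even that $\varepsilon(P)$ stays positive at a fixed $P\neq0$ as $L\to\infty$. Our result is the following.

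**Theorem 1.** *There are an absolute constant $d_0>0$ and constants $Y_0,c,C>0$, depending only on $V$, with the following property. Let*
$$Y=\rho a_0^3\le Y_0,\qquad Y^{1/2}\le a_0/R_0\le Y^{1/2-d_0}.$$
*Then, for all sufficiently large $L$ and all $P\in(2\pi/L)\mathbb Z^3$ with $|P|\le c\rho a_0L$,*
$$c\,\min\big\{\sqrt{\rho a_0}\,|P|,\ \rho a_0\big\}\le\varepsilon(P)\le C|P|\sqrt{\rho a_0+P^2}.\tag{1.2}$$

The lower bound applies to all states of momentum $P$, however many phonons they contain. It shows that a gas moving slower than $c\sqrt{\rho a_0}$ cannot lower its energy by a momentum transfer of size at most $\sqrt{\rho a_0}$. The endpoint $a_0/R_0=Y^{1/2}$ is the scaling of [9], namely a fixed potential divided by $\rho$, but now $L\to\infty$ at fixed $\rho$.

For the infinite volume excitation energy defined in [13], the theorem gives positivity at every nonzero momentum and linear upper and lower bounds on every bounded set. This is part (3) of Conjecture 1.1 there, restricted to bounded momenta. We do not expect linear growth at large momenta, because of vortex rings. We do not obtain the sharp slope. Neither the dilute regime with $a_0/R_0$ fixed nor potentials of infinite range are covered.

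The upper bound follows from a known sum rule [14]. The lower bound cannot be obtained by comparing approximate energies, since any error proportional to the volume destroys it. We use exact transformations of the path integral instead, in three steps.

1. We write the gas as a Gaussian model of divergence free currents with small local corrections. The corrections are unbounded and not convex.
2. We remove the unbounded corrections by conditional expectations on a sequence of growing scales. What remains is a uniformly convex action.
3. For a convex action, Bochner's identity removes one excitation at a time from an eigenfunction, and removing momentum $k$ lowers the eigenvalue by at least $c|k|$. This leads to decay at rate $c|P|$ in imaginary time.

Replacing integer currents by real fields is in the spirit of Fröhlich and Spencer [15]. Polymers with large field regulators are borrowed from the renormalization group for gradient models [16, 17]. Convexity was gained by a partial integration in [18]. The last step builds on the methods of Bakry–Émery and Helffer–Sjöstrand [19, 20] and on a two-norm argument of Lasota–Yorke type [21].

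## II. THE UPPER BOUND

Let $\Psi_0>0$ be the ground state, and write $\langle\cdot\rangle_0$ for expectations in it. A constant trial function gives $E_0\le\frac12N\rho\hat v(0)$. Since $\hat v\ge0$, we have $\sum_{i<j}v\ge\frac12N\rho\hat v(0)-\frac12Nv(0)$. Also $v(0)\le C\rho a_0$, because $\rho R_0^3\ge1$. Hence both the kinetic energy and $\langle\sum_{i,j}v(x_i-x_j)\rangle_0$ are at most $CN\rho a_0$.

Choose a Schwartz function $\phi\ge0$ with $\phi\ge1$ on $\operatorname{supp}V$ and $\hat\phi$ supported in $\{\hat V\ge1\}$. Comparing Fourier coefficients, we get
$$\frac{a_0}{R_0^3}\Big\langle\sum_{i,j}\phi\big((x_i-x_j)/R_0\big)\Big\rangle_0\le CN\rho a_0.\tag{2.1}$$

For $P\ne0$ put $F=\sum_je^{iPx_j}$ and $m_n=\langle\bar F(H_N-E_0)^nF\rangle_0$. Then $m_1=NP^2$ and $\varepsilon(P)^2\le m_3/m_1$. Let $B=[H_N,F]=\sum_je^{iPx_j}(P^2+2P\cdot p_j)$, where $p_j=-i\nabla_j$. Since $H_N$ and $\Psi_0$ are real, $2m_3=\langle[B^*,[H_N,B]]\rangle_0$. Computing the commutators gives
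$$m_3=NP^6+12P^2\sum_j\langle(P\cdot p_j)^2\rangle_0+2\sum_{i<j}\big\langle|e^{iPx_i}-e^{iPx_j}|^2(P\cdot\nabla)^2v(x_i-x_j)\big\rangle_0.$$
We have $|x|^2|\nabla^2v(x)|\le Ca_0R_0^{-3}\phi(x/R_0)$. By (2.1), $m_3\le NP^4(P^2+C\rho a_0)$, which proves the upper bound.

## III. THE LOWER BOUND

Constants $c,C$ depend only on $V$, unless a subscript shows otherwise. We always take $Y$ small first, and then $L$ large. The symbol "const" denotes an irrelevant positive normalization.

### A. Scalings and reduction to a correlation bound

By a theorem of Rudin [22], a smooth radial positive definite function supported in a ball is a countable sum of functions $f_k*\tilde f_k$. Here $\tilde f(x)=\overline{f(-x)}$, and each $f_k$ is supported in the ball of half the radius. We regard $(f_k)$ as one function with values in a real Hilbert space.

Let $\ell_0=C_V(\rho a_0)^{-1/2}$ with $C_V$ large. Take as unit of length any $\ell\in[\ell_0,2\ell_0]$ with $L/\ell\in\mathbb N$, and keep the letters $L,\rho,v,P,\varepsilon$ for the rescaled quantities. Now $L$ is an integer and $\rho$ is of order $Y^{-1/2}$. The function $\rho v$ equals $R^{-3}V(\cdot/R)$ times a number of order one, where $cY^{d_0}\le R\le1/C_V$.

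Fix a small absolute constant $\delta$, put $d_0=\delta/200$, and define the mesh $h$ by $h^{-1/2}=\lfloor\rho^{\delta/2}\rfloor$. In expressions $h^{\pm C}$ the exponent will be absolute and independent of $\delta$. We choose $\delta$ so that the finitely many such powers that occur are at most $\rho^{1/100}$. Rudin's theorem gives
$$\rho v(x-x')=\int u(x''-x)\cdot u(x''-x')\,dx'',\quad\operatorname{supp}u\subset\{|x|\le\tfrac1{10}\},\quad\|u\|_{H^1}\le h^{-1/20}.\tag{3.1}$$
The vector $\bar u=\int u$ has length of order one, and $\rho\hat v(k)\ge c$ for $|k|\le1$.

We shall prove that
$$\varepsilon(P)\ge c\langle P\rangle,\qquad\langle P\rangle:=\operatorname{dist}(P,2\pi\mathbb Z^3).\tag{3.2}$$
In the original units this reads $\varepsilon(P)\ge c\ell^{-2}\langle\ell P\rangle$, and it implies Theorem 1. Indeed, if all $|P_i|\le\pi/(2\ell_0)$, then $\langle\ell P\rangle=\ell|P|$. Otherwise, as $\ell$ varies, some $\ell P_i$ sweeps an interval of length at least $\pi/2$. Its steps are at most $1/10$ when $|P|\le L/(40\ell_0^2)$, so some $\ell$ has $\langle\ell P\rangle\ge1/2$.

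Let $\Psi_P$ be a normalized eigenfunction realizing $\varepsilon(P)$. Put $O=\Psi_P/|\Psi_P|$, with $O=0$ where $\Psi_P=0$. Let $T=2L^8$, and let $H_\vartheta$ be $H_N$ with each $p_j$ replaced by $p_j-\vartheta$. Define
$$Z(\zeta)=\int d\vartheta\ \operatorname{Tr}\big[(1+\zeta_2\bar O)e^{-TH_\vartheta/2}(1+\zeta_1O)e^{-TH_\vartheta/2}\big],$$
where $d\vartheta$ is the uniform probability measure on $[-\pi/L,\pi/L]^3$. In the Feynman–Kac formula, this average selects the path configurations of zero total displacement.

**Proposition III.1.** $\ |\partial_{\zeta_1}\partial_{\zeta_2}Z|\le Z(0)\exp\{CL^3-c\langle P\rangle T\}$.

Let us deduce (3.2). We may assume $\varepsilon(P)\le1$ and $\langle P\rangle\ge2\pi/L$. The kernel of $e^{-H_N}$ lies between $e^{-C_\rho L^6}$ and $e^{C_\rho L^6}$, and $|E_0|\le C_\rho L^6$. Hence $\min\Psi_0$ and $\|\Psi_P\|_1$ are at least $e^{-C_\rho L^6}$. The same is then true of $(\Psi_P,O\Psi_0)=\int|\Psi_P|\Psi_0$.

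The mixed derivative is an average of squared Hilbert–Schmidt norms. Keeping only this matrix element and only $|\vartheta|\le1/T$, we find
$$\partial_{\zeta_1}\partial_{\zeta_2}Z\ge e^{-C_\rho L^6-TE_0-T\varepsilon(P)/2},\qquad Z(0)\le\operatorname{Tr}e^{-TH_N}\le e^{C_\rho L^6-TE_0}.$$
Since $T\langle P\rangle\ge L^7$, (3.2) follows. The rest of the paper proves the proposition.

### B. Lattice currents

Let $\mathsf g_t$ be the heat kernel on $\mathbb R^3$. By Poisson summation,
$$\mathsf g_h(x-x')=\varpi(x+x')\,h^3\sum_{a\in h\mathbb Z^3}\mathsf g_{h/2}(x-a)\,\mathsf g_{h/2}(a-x'),\qquad\varpi=1+O(e^{-c/h}).$$
We cut the Brownian paths at the times $h(\mathbb Z+\frac12)$ and insert this identity in each interval. This attaches a lattice path to each Brownian path.

The vertices of the lattice are $q=(t,a)\in(h\mathbb Z/T\mathbb Z)\times(h\mathbb Z/L\mathbb Z)^3$. For $j\in h\mathbb Z^3$, the edge $e=(q,j)$ leads from $q$ to $(t+h,a+j)$. It has weight $\pi_e=\pi_j\propto e^{-j^2/4h}$, normalized by $\sum_j\pi_j=1$. Let $n'_e$ be the number of jumps along $e$, and $N_q$ the number of paths through $q$. Counting labelings shows that $n'$ has weight $\prod_qN_q!\prod_e\pi_e^{n'_e}/n'_e!$.

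Given $n'$, the paths are reconstructed as follows. At each vertex, match incoming and outgoing jumps uniformly at random. Attach to each jump an independent vector $\mathsf x$ with density $\mathsf g_{h/4}$. A matched pair $j,j'$ at $(t,a)$ carries a Brownian bridge $\omega$ on $[t-\frac h2,t+\frac h2]$, from $a-\frac j2+\mathsf x$ to $a+\frac{j'}2+\mathsf x'$. We call this bridge a *piece*. Each piece contributes one factor $\varpi$.

Call $j$ *short* if $j^2\le3h\log\rho$, and *rare* otherwise. There are at most $h^{-2}$ short $j$. Let $p$ be $\pi$ conditioned on short jumps, and put $\bar n=\rho h^3$. Then
$$\bar np_j\ge\rho^{1/4}h^5\ \ (j\text{ short}),\qquad p_j\ge ch^{3/2}\ \ (|j|\le10\sqrt h),\qquad\bar n\sum_{j\text{ rare}}\pi_j\le\rho^{1/4}.\tag{3.3}$$

To a rare jump from $(t,a)$ we associate a *detour* along short edges. It consists of the jump $0$, followed by a zigzag from $(t+h,a)$ to $(t+h,a+j)$, one coordinate at a time. The step from $b$ to $b+he_i$ runs backwards along $((t,b),0)$ and forwards along $((t,b),he_i)$. Negative steps do the reverse.

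Let $n$ be the restriction of $n'$ to short edges, plus all detours counted with signs. It is an integer, divergence free field with outflow $N_q$ at $q$, flux $N$ in time, and zero total displacement. We call such fields *currents*.

Up to a constant, the time integral of the interaction equals $\frac12\|\Phi\|_2^2$, where
$$\Phi(s,x)=\rho^{-1/2}\Big(\sum_{\text{pieces}}u(x-\omega(s))-\rho\bar u\Big).$$
Consequently,
$$Z(\zeta)=\text{const}\sum_n\mathbb E\Big[\mathcal O_\zeta\,e^{-\|\Phi\|^2/2}\prod_q\Upsilon_q\Big],\qquad\Upsilon_q=\frac{N_q!}{\bar n^{N_q}}\prod_{e\ni q\text{ short}}\Big(\frac{(\bar n\pi_e)^{n'_e}}{n'_e!}\Big)^{1/2}\prod_{\text{pieces at }q}\varpi.\tag{3.4}$$
Under $\mathbb E$ the rare jumps form a Poisson process of intensity $\bar n\pi$. The short counts $n'$ are obtained from $n$ by subtracting the detours, and the pieces are then sampled as above. If some $n'_e$ at $q$ is negative, we put no pieces at $q$ and set $\Upsilon_q=0$. The factor $\mathcal O_\zeta$ is the product of $1+\zeta_1O$ at time $0$ and $1+\zeta_2\bar O$ at time $T/2$.

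### C. The quadratic action

Let $\mathbb T=\mathbb Z_T\times\mathbb Z_L^3$, with the maximum distance and balls $B(z,r)$. Write $A^+$ for the $1$-neighborhood of a set $A$. The *block* $z\in\mathbb T$ consists of the vertices in $z+[0,1)^4$. For functions of $(s,x)$, $\|\cdot\|_z$ denotes the $L^2$ norm on this cube, shifted in time by $-h/2$.

We think of $n$ as $\bar np+\bar n^{1/2}y$. For a real field $y$ on short edges, let $\sigma_q$ be its outflow at $q$. For each edge $e$ entering or leaving $q$, let $\xi_{q,e}=y_e-p_e\sigma_q$. Put
$$|\xi_q|^2=\frac12\sum_{e\ni q}\frac{\xi_{q,e}^2}{p_e},\qquad|y|_z^2=\sum_{q\in z}\big(|\xi_q|^2+h\sigma_q^2\big),\qquad\|y\|_A^2=\sum_{z\in A}|y|_z^2,$$
and $\|y\|=\|y\|_{\mathbb T}$. If $e$ joins $q$ and $q'$, then
$$p_e(\sigma_q-\sigma_{q'})=\xi_{q',e}-\xi_{q,e}.\tag{3.5}$$
Let $\mathcal V$ be the Euclidean space of divergence free $y$ with zero flux in time and zero total displacement.

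A piece at $(t,a)$ is *wild* if it leaves the ball of radius $h^{1/4}$ about $a$. To *freeze* it means to replace it by the constant path $a$. For pieces that are frozen or not wild, (3.1) gives
$$\|u(x-\omega(s))-u(x-a)\|_{L^2(ds\,dx)}\le h^{1/2+1/5}.\tag{3.6}$$

Let $\phi_{ee'}$ be the expectation of $u(x-\omega(s))$ for a piece joining $e$ to $e'$, frozen if it is wild. Let $\bar\phi_q=\sum_{e,e'}p_ep_{e'}\phi_{ee'}$, where $e$ enters and $e'$ leaves $q$. The position $\omega(s)$ is Gaussian with variance at least $ch$. A piece between short edges is wild with probability at most $e^{-c/\sqrt h}$. Thus, by Poisson summation,
$$\Big\|h^3\sum_q\bar\phi_q-\bar u\Big\|_z\le e^{-c/\sqrt h}.\tag{3.7}$$

With wild pieces frozen, the mean contribution of $q$ to $\rho^{1/2}\Phi$, given $n'$, is $N_q^{-1}\sum n'_en'_{e'}\phi_{ee'}$. Linearizing this expression leads us to define
$$\mathcal Uy=h^{3/2}\sum_q\sum_{e,e'}\big(p_ep_{e'}\sigma_q+\xi_{q,e}p_{e'}+p_e\xi_{q,e'}\big)\phi_{ee'},\qquad Q_z(y)=\sum_{q\in z}|\xi_q|^2+\|\mathcal Uy\|_z^2.$$
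The form $Q=\sum_zQ_z$ is a lattice version of Bogoliubov's action. Let $\nu_0\propto e^{-Q/2}$ be the Gaussian measure on $\mathcal V$. Each $Q_z$ has rank at most $h^{-7}$.

**Lemma III.1.** *For divergence free $y$,*
$$Q(y)\ge c\|y\|^2,\qquad h^C|y|_z^2\le Q_z(y)\le C\|y\|_{z^+}^2.\tag{3.8}$$
*The form $Q'_z=h^8Q_z+h^{1/5}\|\mathcal U\cdot\|_z^2$ satisfies $Q'_z\le Q_z/4$ and $\nu_0(Q'_z)\le1$.*

*Proof.* Let $\mathcal U_0$ be $\mathcal U$ with all pieces frozen. By (3.6) and the Schwarz inequality, $\|(\mathcal U-\mathcal U_0)y\|_z\le Ch^{1/5}\|y\|_{z^+}$. At each time, $\|\mathcal U_0y\|^2$ is a quadratic form in $\sigma$ with Fourier multiplier $h\sum_{m\in\mathbb Z^3}\rho\hat v(k+2\pi m/h)$. This multiplier lies in $[0,Ch]$, and it is at least $ch$ for $|k|\le1$. The upper bound in (3.8) follows.

By (3.5), $\sum_ep_e(\sigma_q-\sigma_{q'})^2\le4\sum_q|\xi_q|^2$. The left side dominates the form with multiplier $1-|\hat p(k)|$, which is at least $c\min(hk^2,1)$ by (3.3). This controls the modes $|k|\ge1$ and proves the first inequality.

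The edges with $j\in\{0,he_1,he_2,he_3\}$ connect the block $z$. So (3.5) shows that $\sigma$ differs from a constant $\sigma_0$ by at most $h^{-C}Q_z^{1/2}$ there. In the central half of the block, only vertices of $z$ contribute to $\mathcal Uy$. By (3.7), $\mathcal Uy$ equals $h^{-3/2}\sigma_0(\bar u+o(1))+O(h^{-C}Q_z^{1/2})$ in $L^2$ of this region. This bounds $\sigma_0$ and proves the local lower bound.

Finally, for $y\in\mathcal V$ the conservation law gives
$$|\hat\sigma_{t+h}(k)-\hat p(k)\hat\sigma_t(k)|=\Big|\sum_j(e^{-ikj}-\hat p)\,\hat\xi_{t,j}\Big|\le(1-\hat p^2)^{1/2}\Big(\sum_j|\hat\xi_{t,j}|^2/p_j\Big)^{1/2},$$
where $j$ labels outgoing edges. We have $\hat\sigma_t(0)=0$, and $|\hat p(k)|^{T/h}\le\frac12$ for $k\ne0$. Iterating around the time circle and using the Schwarz inequality yields $\sum_a\sigma_{(t,a)}^2\le CQ(y)$.

Hence the vector $(\sigma,\xi/\sqrt p)$ at a fixed time has covariance at most $C$. The map from this vector to $\mathcal Uy$, restricted to one block and one time step, has squared Hilbert–Schmidt norm at most $Ch\|u\|_2^2$. Therefore $\nu_0(\|\mathcal Uy\|_z^2)\le Ch^{-1/10}$. Also $\nu_0(Q_z)\le\operatorname{rank}Q_z$, and the last claim follows. ∎

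### D. Local currents

Let $\mathcal V_z$ be the space of divergence free fields supported within distance $R_1$ of $z$, where $R_1$ is a large absolute constant. We shall also use cubical chains on $\mathbb T$, with boundary operator $\partial$ and the $\ell^2$ norm. The point of the next two lemmas is that their constants do not depend on $h$.

**Lemma III.2.** *Every divergence free field can be written as*
$$g=\sum_zg_z+I\Pi g,\qquad g_z\in\mathcal V_z.\tag{3.9}$$
*Here $\Pi g$ is a $1$-cycle on $\mathbb T$, and $I$ maps $1$-chains to fields and cycles to divergence free fields. All the maps are linear, commute with translations of $\mathbb T$, and have bounded range and norm.*

*Proof.* For functions on vertices put $\|f\|_*^2=h^{-1}\sum f_q^2$. Suppose that $f$ has zero sum and is supported in a ball of bounded radius. We claim that $f=\operatorname{div}y$, with $y$ supported in a ball of bounded radius and $\|y\|\le C\|f\|_*$.

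Let $M_t$ be the sum of $f$ over the times up to $t$, so that $M_t^2\le Ch^{-3}\|f\|_*^2$. Let $\varphi$ be a smooth spatial bump of unit width and unit sum. The field with $y_{(q,j)}=p_j\varphi(a)M_t$ has norm at most $C\|f\|_*$. Subtract its divergence from $f$. Since $p*\varphi-\varphi=O(h^4)$, the remainder has $*$-norm at most $C\|f\|_*$. It also has zero sum at each time.

This remainder is the divergence of a field with $\sigma=0$ and the required bound. That assertion is dual to the following Poincaré inequality on a spatial cube of bounded integer side:
$$\sum_a(\psi_a-\bar\psi)^2\le\frac Ch\sum_a\sum_{j,j'}p_jp_{j'}(\psi_{a+j}-\psi_{a+j'})^2.$$
To prove it, divide the cube into cells of side $\sqrt h$. By (3.3), the triple sum controls the squared deviations of $\psi$ from its mean on all pairs of adjacent cells. The Poincaré inequality for the grid of cells costs the factor $C/h$. This proves the claim.

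Now let $(\chi_z)$ be a smooth partition of unity by translates, evaluated at the starting point of each edge. The function $f_z=\operatorname{div}(\chi_zg)$ is given by
$$f_z(q)=\sum_{e:\,q'\to q}(\chi_z(q)-\chi_z(q'))(p_e\sigma_q+\xi_{q,e})=O(h|\sigma_q|+\sqrt h\,|\xi_q|).$$
So $\|f_z\|_*$ is bounded by the norm of $g$ near $z$.

Let $\varphi_z$ be the indicator of block $z$, normalized in $\|\cdot\|_*$. Choose $c_{zz'}$ so that $\chi_{z'}f_z-c_{zz'}\varphi_{z'}$ has zero sum. All row and column sums of $(c_{zz'})$ vanish. Let $\mathcal S_{z'}$ be a linear solution operator near $z'$, as provided by the claim. Let $I$ send an edge $(z,z')$ to a local field with divergence $\varphi_z-\varphi_{z'}$. Let $\Pi_zg$ be a $1$-chain near $z$, linear in $g$, with net outflows $c_{zz'}$. Make all these choices covariantly. Then
$$g_z=\chi_zg-\sum_{z'}\mathcal S_{z'}(\chi_{z'}f_z-c_{zz'}\varphi_{z'})-I\Pi_zg,\qquad\Pi=\sum_z\Pi_z$$
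have the stated properties. ∎

Let $\mathcal B=\bigoplus_z\mathcal V_z$, with norm $|\beta|^2=\sum\|\beta_z\|^2$, and put $\Sigma\beta=\sum\beta_z\in\mathcal V$. Write $\mathcal B_\Omega$ for the direct sum over $z\in\Omega$. Let $\mathcal Z$ consist of the $\beta\in\ker\Sigma$ for which $\bar n^{1/2}\beta$ is integer valued.

A *gauge transformation* is a linear combination of elements of $\ker\Sigma$ whose supports have diameter at most $R_2$. Here $R_2\gg R_1$ is another absolute constant. We write $\beta\sim\beta'$ if the difference is a gauge transformation. From now on, momentum refers to the spatial translations $\mathbb Z_L^3$.

**Lemma III.3.**

(a) *For $1\le r\le L/10$, each $\beta$ is equivalent to a $\beta'$ whose norm on $B(z,r)$ is at most $Cr^C\|\Sigma\beta\|_{B(z,r+C)}$.*

(b) *If $g\in\mathcal V\otimes\mathbb C$ has momentum $k$ with $\langle k\rangle\ne0$, then $g=\Sigma\beta$ with $\sup_t\sum_{z_0=t}\|\beta_z\|^2\le C\|g\|^2/\langle k\rangle$.*

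(c) *Modulo gauge transformations, $\ker\Sigma$ is spanned by six elements. Each of them is equivalent to an element of $\mathcal Z$ and satisfies $\sup_t\sum_{z_0=t}\|\beta_z\|^2\le1$.*

(d) *If $g\in\mathcal V$ is $Q$-orthogonal to $\mathcal V_{z'}$ for all $z'\in B=B(z,r)$, then $|g|_z^2\le C|B|^{-1}\|g\|_B^2$.*

*Proof.* For a $2$-chain $b$, define $\hat b\in\mathcal B$ by letting $\hat b_z$ be $I\partial$ of the part of $b$ based at $z$. If $b$ is a boundary, then $\hat b\sim0$. Apply (3.9) to each $\beta_z$, and fill the local cycle $\Pi\beta_z$ by a local $2$-chain. Summing over $z$ gives
$$\beta\sim(g_z)_z+\hat b,\qquad g=\Sigma\beta,\qquad\partial b=\Pi g.\tag{3.10}$$
By the discrete Poincaré lemma on a cube, we can change $b$ by a boundary so that on $B(z,r)$ it is bounded by $Cr^C$ times $\Pi g$ on a slightly larger cube. This proves (a).

For (b), take the right side of (3.10) with $b=\partial^*(-\Delta)^{-1}\Pi g$. Then use the Schwarz inequality and $T^{-1}\sum_\omega(\omega^2+\langle k\rangle^2)^{-1}\le C/\langle k\rangle$, where $\omega$ runs over the frequencies of $\mathbb Z_T$.

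For (c), note that (3.10) is purely algebraic. It also holds if $\varphi_z$ is $\bar n^{-1/2}$ times the indicator of one vertex, and $I$ sends edges to $\bar n^{-1/2}$ times lattice paths. So $\ker\Sigma$ is spanned, modulo gauge transformations, by the elements $\hat b\in\mathcal Z$ for which $b$ is one of the six coordinate $2$-tori. Replace each torus by the average of its translates. This average is homologous to it and has coefficients at most $L^{-2}$. The supremum is then at most $C_\rho L^{3-4}\le1$.

For (d), lift $g$ to $\mathbb Z^4$. Let $g'$ be the difference between $g$ and one of its unit translates. Then $\Pi g'$ is the boundary of the prism swept out by $\Pi g$. Hence $g'=\sum\beta_z$ with $\|\beta_z\|\le C\|g\|_{B(z,C)}$. For a cutoff $\chi$ supported well inside $B$, orthogonality gives
$$Q\Big(\sum_z\chi(z)\beta_z\Big)=-\frac12\sum_{z,z'}(\chi(z)-\chi(z'))^2Q(\beta_z,\beta_{z'}).$$
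By (3.8), the norm of $g'$ on the cube of half the radius is at most $C/r$ times the norm of $g$ on the full cube. Apply this three times and use the discrete Sobolev inequality in four dimensions. It follows that $|g|_z^2$ is at most $C$ times its average over the lifted cube. That average is comparable to the average over $B$. ∎

We next make the current continuous. Choose, covariantly, a basis of each $\mathcal V_z$ consisting of $\bar n^{-1/2}$ times the fundamental cycles of a spanning forest. Let $\mathcal M$ be the set of pairs $m=(n,\alpha)$, where $n$ is a current and each $\alpha_z$ lies in the half-open parallelepiped spanned by this basis. Put
$$y(m)=\bar n^{-1/2}(n-\bar np)+\Sigma\alpha\in\mathcal V.$$
By (3.3), $|\Sigma\alpha|_z\le h^{-C}\rho^{-1/8}$.

The group $\mathcal B$ acts on $\mathcal M$: add $\beta$ to $\alpha$, and carry the integer parts over to $n$. The action preserves the product of counting and Lebesgue measure, and $y(m+\beta)=y(m)+\Sigma\beta$. It is transitive, because two currents differ by an integer combination of small cycles. Thus $\mathcal M\cong\mathcal B/\mathcal Z$, and the fibers of $y$ are the tori $\ker\Sigma/\mathcal Z$.

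We regard measures on $\mathcal V$ as measures on $\mathcal M$ that are uniform on the fibers. A function on $\mathcal M$ is *supported in* $X\subset\mathbb T$ if it is invariant under $\mathcal B_{X^c}$.

### E. Expansion around the quadratic action

With $y=y(m)$, put
$$F_z=e^{c_0}\prod_{q\in z}\Upsilon_q\cdot\exp\big\{\tfrac12Q_z(y)-\tfrac12\|\Phi\|_z^2\big\}.$$
The constant $c_0$ is fixed by Stirling's formula below, and $|c_0|\le h^{-7}$. Then (3.4) becomes $Z(\zeta)=\text{const}\cdot\nu_0\big(\mathbb E[\mathcal O_\zeta\prod_zF_z]\big)$.

Call a rare jump *wild* if $|j|\ge h^{1/4}/20$. Its *reach* is the set of blocks met by its detour. The reach of a wild piece consists of the blocks of its time layer that lie within distance $1$ of its trace, or of the segment from its vertex to its starting point. Every reach is connected.

The next lemma holds also when some rare jumps are deleted and some wild pieces are frozen, with $n$ kept fixed. We use the following notation.

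- $\tilde\Phi$ is $\Phi$ with all wild pieces frozen, minus its conditional mean given the rare jumps.
- $\mathsf n_z$ is the number of detour edges meeting $z^+$, plus the number of unfrozen wild pieces whose reach meets $z^+$.
- $\Delta_z=\rho^{-1/10}+\rho^{-2/5}\mathsf n_z$.
- $\Theta_z=\prod_{q\in z}\max(1,N_q/\bar n)^{r_q/2}$, where $r_q$ counts the rare jumps entering or leaving $q$.

Finally, a block is *large* if $|y|_z>\Lambda$. Here $\Lambda$ is a large absolute power of $1/h$, to be fixed in the proof of Lemma III.5.

**Lemma III.4.** *With an exponent $C$ independent of $\Lambda$,*
$$\max(F_z,1)\le\Theta_z\exp\big\{\tfrac12Q_z-h^{-10}|y|_z+\Delta_z+h^{-C}(1+\|\tilde\Phi\|_z)\big\}.\tag{3.11}$$
*If $z^+$ contains no large block, then*
$$|F_z-1|\le\exp\big\{C\Delta_z+C(1+\|\mathcal Uy\|_z)\|\tilde\Phi\|_z\big\}-1.\tag{3.12}$$

*Proof.* The right side of (3.11) is at least $1$ by (3.8), so we may assume $F_z\ne0$. Since $N!/(N-r)!\le N^r$,
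$$\Upsilon_q\le\exp(N_qe^{-c/h})\max(1,N_q/\bar n)^{r_q/2}\,(\mathsf P_q^{\rm in}\mathsf P_q^{\rm out})^{1/2}.\tag{3.13}$$
Here $\mathsf P_q^{\rm in}$ and $\mathsf P_q^{\rm out}$ are the multinomial probabilities, with parameters $p$, of the incoming and outgoing short counts.

Let $\mathsf D$ be the largest value of $|n'_e-N'p_e|/\sqrt{\bar np_e}$ in the block, where $N'$ is the total of the multinomial in question. Chernoff's bound for this one count gives, for any $\lambda=h^{-C}$,
$$\prod_{q\in z}(\mathsf P_q^{\rm in}\mathsf P_q^{\rm out})^{1/2}e^{-\|\Phi\|_z^2/2}\le\exp\Big\{-\lambda(\mathsf D+\|\Phi\|_z)+C\lambda^2\big(1+\max_{q\in z}N_q/\bar n\big)\Big\}.$$
Moreover, $N_q/\bar n\le2+\rho^{-1/3}|y|_z$.

The mean contribution of $q$ to $\rho^{1/2}\Phi$, with wild pieces frozen, differs from $N_q\bar\phi_q$ by at most $h^{-C}(\bar n^{1/2}\mathsf D+r_q)$. Detours use only edges with $p_e\ge ch^{3/2}$. The proof of the local lower bound in (3.8) therefore gives
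$$|y|_z\le h^{-C}\big(\mathsf D+\|\Phi\|_z+\|\tilde\Phi\|_z+\rho^{-1/8}+\rho^{-1/2}\mathsf n_z\big).$$
Choosing $\lambda$ to be a large enough power of $1/h$ proves (3.11).

For (3.12), suppose first that $\mathsf n_z\le\rho^{0.45}$. Put $\eta=h^{-C}(\rho^{-1/8}+\rho^{-1/2}\mathsf n_z)$, so that $\eta\le\min(1,\Delta_z)$. Stirling's formula and (3.3) give
$$\log\Upsilon_q=c_1+\tfrac12\sigma_q^2-\tfrac14\sum_{e\ni q}y_e^2/p_e+O(\eta)=c_1-\tfrac12|\xi_q|^2+O(\eta),$$
with $c_1$ independent of $q$ and of the configuration. We take $c_0=-h^{-4}c_1$. By (3.7) and the definition of $\mathcal U$, we also have $\|\Phi-\mathcal Uy-\tilde\Phi\|_z\le\eta$. After increasing the exponent in $\eta$, we obtain
$$\log F_z=-(\mathcal Uy,\tilde\Phi)_z-\tfrac12\|\tilde\Phi\|_z^2+O\big(\eta(1+\|\tilde\Phi\|_z)\big).$$
Since $1-e^{-x^2/2}\le x$, this implies (3.12).

If instead $\mathsf n_z>\rho^{0.45}$, then $\Delta_z\ge\rho^{0.05}$. In this case (3.13) gives $F_z\le\Theta_z\exp(h^{-C})\le e^{2\Delta_z}$, which suffices. ∎

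For $A\subset\mathbb T$ we define $\mathcal W(A)$ as follows. Delete the wild jumps whose reach is not contained in $A$, and construct the pieces. Freeze the wild pieces whose reach is not contained in $A$. Then let $\mathcal W(A)=\mathbb E\prod_{z\in A}F_z$. The factor $1+\zeta_1O$ is included if $A$ contains the layer $z_0=0$, and the factor $1+\zeta_2\bar O$ if $A$ contains the layer $z_0=T/2$. We attach independent sequences of random variables to the vertices and edges, so that all these constructions use one probability space. Put
$$K(\Gamma)=\sum_{A\subset\Gamma}(-1)^{|\Gamma\setminus A|}\mathcal W(A),\qquad\text{so that}\qquad Z(\zeta)=\text{const}\cdot\nu_0\Big(\sum_\Gamma K(\Gamma)\Big).\tag{3.14}$$
The function $K(\Gamma)$ is supported in the $(R_1+5)$-neighborhood $X(\Gamma)$ of $\Gamma$. By independence, $\mathcal W$ and $K$ are multiplicative over sets whose neighborhoods $X$ are disjoint.

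**Lemma III.5.** *Let $H$ be the set of $z\in\Gamma$ such that $z^+$ contains a large block, and put $l_z=\lceil\|y\|_{z^+}\rceil$. For every $\epsilon>0$ and all large $\rho$, at $\zeta=0$,*
$$|K(\Gamma)|\le(C\epsilon)^{|\Gamma|}\exp\Big\{\frac12\sum_{z\in\Gamma^+\setminus H}Q'_z+\sum_{z\in H}\Big[\Big(\frac12-\frac1{l_z}\Big)Q_z-h^{-9}l_z\Big]\Big\}.\tag{3.15}$$
*The coefficients of $\zeta_1$, $\zeta_2$ and $\zeta_1\zeta_2$ satisfy the same bound with an extra factor $e^{C_\epsilon L^3}$.*

*Proof.* In the construction of $\mathcal W(A)$, consider all wild jumps, deleted or not, and all wild pieces, frozen or not. Let $\mathsf R$ be the union of those of their reaches that lie in $\Gamma$. Changing $A\subset\Gamma$ outside $\mathsf R$ changes neither $\mathsf R$ nor any $F_z$. Summing first over $A\setminus\mathsf R$ therefore gives
$$|K(\Gamma)|\le2^{|\Gamma|}\max_A\ \mathbb E\prod_{z\in\Gamma}\big(|F_z-1|+1_{\mathsf R}(z)\big).$$

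On $H$ we use (3.11). Elsewhere we use (3.12) and $e^x-1\le\epsilon e^{x/\epsilon}$. Put $\lambda_z=h^{-C}$ on $H$, and $\lambda_z=C_\epsilon(1+\|\mathcal Uy\|_z)$ elsewhere. We claim that the remaining random factor satisfies
$$\log\mathbb E\Big[\prod_H\Theta_z\ e^{C_\epsilon|\mathsf R|+\sum_\Gamma(C_\epsilon\Delta_z+\lambda_z\|\tilde\Phi\|_z)}\Big]\le C\sum_{z\in\Gamma}\big(1+\rho^{-1/10}\|y\|_{z^+}\big)\big(1+h^{2/5}\lambda_z^2\big).\tag{3.16}$$
To prove this, condition on the rare jumps and separate the terms containing $\tilde\Phi$ by the Schwarz inequality. There are three contributions.

*The field $\tilde\Phi$.* Generate each matching as a product of independent transpositions. Changing one transposition, one vector $\mathsf x$ or one bridge changes a bounded number of pieces. By (3.6), it changes $\tilde\Phi$ by at most $C\rho^{-1/2}h^{1/2+1/5}$, in a bounded number of blocks. The number of pieces in $z^+$ is at most $C\rho h^{-1}(1+\rho^{-1/3}\|y\|_{z^+})$. The Efron–Stein inequality bounds the mean of $\sum\lambda_z\|\tilde\Phi\|_z$, and the bounded differences inequality bounds its centered exponential moment [23]. Both bounds are within the right side of (3.16).

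*Wild pieces.* Give a jump $j$ the size $\lfloor20h^{-1/4}|j|\rfloor$, and define the size of a vector $\mathsf x$ in the same way. Write each bridge as a Brownian motion minus a linear function. Its size is the number of successive displacements by $h^{1/4}/20$ that this motion makes in time $h$.

A piece whose five ingredients all have size zero is not wild. The reach of a wild piece or jump has at most $C$ blocks per unit of size. A Gaussian ingredient has size at least $k$ with probability at most $e^{-ck/\sqrt h}$. So the Gaussian ingredients contribute to (3.16) at most $e^{-c/\sqrt h}$ times the number of pieces in $\Gamma$.

*Rare jumps.* Each rare jump near $\Gamma$, with endpoints $q,q'$, is left with a factor at most
$$f=\max\big(1,N_q/\bar n,N_{q'}/\bar n\big)\exp\big\{C_\epsilon\rho^{-2/5}h^{-1}+C_\epsilon\operatorname{size}(j)\big\}.$$
Only endpoints in $\Gamma$ enter the maximum. The logarithm of the Poisson expectation is $\sum\bar n\pi_j(f-1)$. By (3.3) and the Gaussian decay of $\pi$, it is at most $\rho^{-1/10}\sum_\Gamma(1+|y|_z)$. This proves (3.16).

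For $z\notin H$, the summand on the right of (3.16) is at most $C+\frac12h^{1/5}\|\mathcal Uy\|_z^2$. For $z\in H$ it is at most $h^{-C}+l_z$. Now choose $\Lambda$ larger than this power of $1/h$ and the one in (3.11). By (3.8), we can also arrange that $\frac12h^8Q_z\ge h^{-10}|y|_z$ on large blocks.

Every large block of $\Gamma^+$ then supplies a factor $\exp(-h^{-10}|y|_z)$. If the block lies in $\Gamma$, the factor comes from (3.11). Otherwise it comes from inserting $e^{Q'_z/2}$. The product of these factors is at most $\exp(-ch^{-10}\sum_Hl_z)$. Since $Q_z/l_z\le Cl_z$, (3.15) follows.

For the other coefficients, add the relevant layers to $\mathsf R$ and use $|O|\le1$. ∎

### F. Convex actions

For a function on $\mathcal M$, put $[F]=|F|+|\nabla F|+\frac12|\nabla^2F|$, with derivatives taken along $\mathcal B$. Then $[FG]\le[F][G]$. For connected $X\subset\mathbb T$ put $\mathsf d(X)=1+\operatorname{diam}X$. Let $M$ be a large constant, to be chosen below. The constants in this subsection do not depend on it.

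An *action of range $r$* is a function $S=\frac12Q+W$, with $W=\sum_\gamma W_\gamma$. The $W_\gamma$ are real and gauge invariant, and their family is invariant under all translations of $\mathbb T$. Each $W_\gamma$ is supported in a connected set $X_\gamma$ with $\mathsf d(X_\gamma)\le\min(r,L/10)$, and
$$\|W\|:=\sup_z\sum_{X_\gamma\ni z}e^{\mathsf d(X_\gamma)}\sup[W_\gamma]\le1/M.$$
By Lemma III.3(a), $W$ is a function of $y$ alone, and
$$|W'(g)|\le C\|W\|\sum_z|g|_z,\qquad|W''(g,g')|\le C\|W\|\sum_{|z-z'|\le2r+C}e^{-|z-z'|/4}|g|_z|g'|_{z'}.\tag{3.17}$$
In particular $c\le S''\le C$ on $\mathcal V$. Let $\nu\propto e^{-S}$. Let $E_\Omega$ be the conditional expectation that averages over the orbits of $\mathcal B_\Omega$.

A measure $e^{-S}$ with $S''\ge c$ satisfies the Poincaré, logarithmic Sobolev, Gaussian concentration and Talagrand transport inequalities, with constants depending only on $c$ [19]. This applies to the law of $y$ under $\nu$ and under $E_\Omega$. Thus we can fix $\kappa\in(0,1/36]$ such that every $1$-Lipschitz function $D(y)$ satisfies
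$$E_\Omega\,e^{4\kappa(D-E_\Omega D)^2}\le2.\tag{3.18}$$
We record two further consequences.

First, a shift $\beta\in\mathcal B_{\Omega^c}$ changes the conditional law by a likelihood ratio. The function $\partial_\beta S$ is $C|\beta|$-Lipschitz. So the first two derivatives of this ratio in unit directions are bounded in $L^2(E_\Omega)$. Therefore
$$[E_\Omega F]\le C\big(E_\Omega[F]^2\big)^{1/2}.\tag{3.19}$$
For the same reason, $E_\Omega D$ has bounded first and second derivatives if $D$ is $1$-Lipschitz and supported in $\Omega$.

Second, let $\nu'$ belong to an action $S+W_1$. By the transport and logarithmic Sobolev inequalities and (3.17), there is a coupling of $\nu$ and $\nu'$ with $\mathbb E\|y-y'\|^2\le C\|W_1\|^2|\mathbb T|$. Averaging this coupling over translations gives
$$\mathbb E|y-y'|_z^2\le C\|W_1\|^2\qquad\text{for every }z.\tag{3.20}$$

The next lemma shows that a set of small density is only weakly influenced from outside.

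**Lemma III.6.** *Let $\mu\ge0$ be a function on $\mathbb T$, let $\theta>0$, and let $r$ be large. Call a ball $B$ heavy if its radius is at least $r$ and $\mu(B)\ge\theta|B|$. Suppose that $B(z,r)$ is heavy whenever $\mu(z)>0$. Let $\Omega$ be the union of the heavy balls, and $\Omega'$ the union of their doubles. For $g\in\mathcal V$, let $\tilde g$ be $g$ minus its $Q$-orthogonal projection onto $\Sigma\mathcal B_\Omega$. Then*
$$|\Omega'|\le C\mu(\mathbb T)/\theta,\qquad\|g-\tilde g\|\le C\|g\|_{\Omega'},\qquad\sum_z\mu(z)|\tilde g|_z^2\le C\theta\|g\|_{\Omega'}^2.$$

*Proof.* The first bound follows from Vitali's covering lemma. The second follows from (3.8) and $Q(g-\tilde g)=Q(g,g-\tilde g)$.

If $\Omega=\mathbb T$, then $\tilde g=0$. Otherwise put $r(z)=\operatorname{dist}(z,\Omega^c)$. For $\mu(z)>0$ we have $r(z)>r$, and $B(z,r(z))$ is not heavy. Apply Lemma III.3(d) on $B_z=B(z,r(z)/4)$.

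Fix $z'$. Among the $z\in\operatorname{supp}\mu$ with $z'\in B_z$, choose $z_*$ with the largest $r(z)$. All of these points lie in $B(z_*,r(z_*))$ and have $r(z)\ge r(z_*)/2$. So the total coefficient of $|\tilde g|_{z'}^2$ is at most $C\theta$. ∎

### G. Removing the large fields

A *polymer* has a connected support $X$ and an activity $K$ supported in $X$. For a countable collection of polymers, let $\Xi$ be the sum of $\prod K$ over all families with pairwise disjoint supports.

An activity may carry one of the marks $\zeta_1,\zeta_2,\zeta_1\zeta_2$. Its support then contains the corresponding layers. In all our collections, the unmarked activities are real and their family is invariant under the translations of $\mathbb T$. A spatial translation by $a$ acts on the whole collection by multiplying $\zeta_1$ by $e^{iPa}$ and $\zeta_2$ by $e^{-iPa}$. Every operation below preserves these properties.

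**Lemma III.7.** *Give the polymers weights $w\ge0$ and sizes $\mathsf v\ge0$, and let $0<\tau\le1$. Consider the sets of $n$ polymers for which some connected set of at most $\sum\mathsf v$ sites contains a given site and meets every support. The sum of $\prod w$ over these sets is at most*
$$\Big(C\tau^{-4}\sup_z\sum_{X\ni z}w\,e^{\tau\mathsf v}\Big)^n.$$

*Proof.* Walk around a spanning tree of the connected set, starting at the given site $z^0$. This orders the polymers and selects points $z^i\in X_i$ with $\sum|z^i-z^{i-1}|\le2\sum\mathsf v_i$. Insert $1\le\prod_ie^{\tau\mathsf v_i-\tau|z^i-z^{i-1}|/2}$, and sum over polymers and points. ∎

We also need a rule for merging polymers. Suppose that each family is assigned a set $\Omega'$ which increases with the family and is a union of balls meeting its supports. The *closure* of the family is the union of $\Omega'$ and the supports.

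Consider the partitions of a family into parts with disjoint closures. By monotonicity they are closed under common refinement, so there is a finest one. Call the family a *cluster* if this finest partition is trivial. Families with disjoint supports then correspond bijectively to sets of clusters with disjoint closures. The closure of a cluster is connected, since otherwise its components would split the cluster.

We now choose the scales. Let $\lambda\le1/8$ be a small constant, to be fixed below independently of $M$, and assume $M^{-1/100}\le\lambda$. Let $J$ be the least integer with $M^J\ge|\mathbb T|=2L^{11}$. For $100\le j<J$, let $r_j$ be the least radius with $|B(0,r_j)|\ge M^j$, and put $r_J=T$. Since $M^J\le L^{12}$, we have
$$|B(0,r_j)|\le CM^j,\qquad\min(r_j,L/10)\ge cM^{j/12},\qquad r_j/|B(0,r_j)|\le CM^{-j/4}.\tag{3.21}$$
Also $r_{j+1}\ge10r_j$ for $j+1<J$. Put $\tau_j=\lambda^jM^{-2}\ge M^{-3j/100}$.

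A *system of order $j$* consists of an action of range $r_j$ with $\|W\|\le\sum_{100\le i<j}M^{-i}$, together with a collection of polymers with gauge invariant $C^2$ activities. Each polymer has a weight $w$, a function $D(y)\ge0$, and a *core* $A\subset X$. The core is a possibly empty union of balls of radius $r_j$. We require
$$|D(y)-D(y')|\le\|y-y'\|_A,\qquad\nu(D^2)\le\lambda^j|A|,\qquad[K]\le w\,e^{\kappa D^2-\lambda^j|A|},\tag{3.22}$$
$$\sup_z\sum_{X\ni z}w\,e^{\mathsf d(X)+\tau_j|X|}\le M^{-2j}.\tag{3.23}$$
An empty core forces $D=0$, so that the activity is bounded. For polymers with disjoint supports, (3.22) passes to the product, with $A=\bigcup A_i$, $D^2=\sum D_i^2$ and $w=\prod w_i$. By (3.18), $\Xi$ converges absolutely in $L^1(\nu)$.

**Theorem III.1.** *For each $100\le j\le J$ there is a system of order $j$ such that*
$$Z(e^{-CL^3}\zeta)=\text{const}\cdot\nu(\Xi).\tag{3.24}$$
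*For $j=J$ all cores are empty.*

*Proof.* **The first scale.** We take $W=0$. Decompose the sets $\Gamma$ in (3.14) into minimal parts with disjoint neighborhoods $X(\Gamma)$. Split each resulting activity according to its mark and to the values of $H$ and $(l_z)_{z\in H}$. After the rescaling of $\zeta$, all these polymers obey (3.15).

To a family of them we apply Lemma III.6 with $r=r_{100}$ and $\theta=1/|B(0,r)|$. The function $\mu$ is the sum over the family of $1_X+\sum_{z\in H}l_z1_{z^+}$. Form clusters, and replace the product of the activities in each cluster by $K'=E_\Omega\prod K$. This leaves $\nu_0(\Xi)$ unchanged, because the other clusters are supported outside $\Omega$. We take $\Omega'$ as both the support and the core of $K'$.

The function $K'$ is gauge invariant. Indeed, an element of $\ker\Sigma$ of diameter at most $R_2$ either lies in $\mathcal B_\Omega$ or avoids the original supports.

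On an orbit of $\mathcal B_\Omega$ we have $y=\tilde y+y'$, where $y'$ is a centered Gaussian with action $Q/2$. Use
$$\tfrac12Q'_z(y)\le Q'_z(y')+Q'_z(\tilde y),\qquad\big(\tfrac12-\tfrac1l\big)Q_z(y)\le\tfrac12\big(1-\tfrac1l\big)Q_z(y')+l\,Q_z(\tilde y).$$
By Lemma III.1, the terms $Q'_z(y')$ increase the Gaussian integral by at most $e^{2\sum|X|}$. Now include the sites of $H$ one at a time. Each changes the quadratic form by a form of rank at most $h^{-7}$, and leaves at least the fraction $1/l_z$ of it. It therefore costs a factor at most $l_z^{h^{-7}}$.

A shift outside $\Omega$ does not change $\prod K$. It only tilts the law of $y'$ by a linear function of bounded norm. So $K'$ is $C^2$, and its derivatives cost a further factor $C(1+\max l_z)$. Put
$$s=\sum|X|+h^{-8}\sum_Hl_z,\qquad\bar D^2=\sum_{\Gamma^+\setminus H}Q'_z(\tilde y)+\sum_Hl_zQ_z(\tilde y),$$
where all sums extend over the cluster. We have shown that
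$$[K']\le\epsilon^{\sum|\Gamma|}\exp\Big\{Cs-h^{-9}\sum_Hl_z+\bar D^2\Big\}.$$

Since $\tilde y$ and $y'$ are independent under $\nu_0$, we have $\nu_0(\bar D^2)\le s$. By Lemma III.6, $\bar D$ is $\eta$-Lipschitz for $\|\cdot\|_{\Omega'}$, with $\eta^2=C\theta\le\kappa/2$. Thus $D=(\bar D-\sqrt s)_+/\eta$ is $1$-Lipschitz, and
$$\bar D^2\le2s+\kappa D^2,\qquad\nu_0(D^2)\le C\le\lambda^{100}|\Omega'|.$$
Finally, $|\Omega'|\le C_M(\sum|X|+\sum_Hl_z)$. At most $C^n$ minimal parts $\Gamma$ of size $n$ have a given site in $X(\Gamma)$. Lemma III.7 now gives (3.23), if $\epsilon$ and then $h$ are small enough in terms of $M$.

**From $j$ to $j+1$: conditional expectations.** For a family with total core $A$, apply Lemma III.6 with $\mu=1_A$, $r=r_{j+1}$ and $\theta=c/M$. Its hypothesis holds because $A$ is a union of balls of radius $r_j$. We get $|\Omega'|\le CM|A|$. Form clusters. A cluster with empty core is a single polymer, and we leave it unchanged.

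For any other cluster, put
$$s=\lambda^j|A|\ge1,\qquad K'=E_\Omega\prod K_i,\qquad\bar D=E_\Omega D.$$
The function $K'$ is supported in the closure $X'$. By (3.18) and (3.19),
$$[K']\le Cw\,e^{2\kappa\bar D^2-s}.$$

We claim that $\bar D$ is $\eta$-Lipschitz for $\|\cdot\|_{\Omega'}$, with $\eta=CM^{-1/2}$. For $g\in\mathcal V$,
$$\partial_g\bar D=\partial_{\tilde g}\bar D=E_\Omega\,\partial_{\tilde g}D-\operatorname{Cov}_\Omega(D,\partial_{\tilde g}W),$$
because $Q(y,\tilde g)$ is constant on the orbit. The first term is at most $\|\tilde g\|_A$. The second is at most $C\|W\|\,\|\tilde g\|_{\Omega'}$, by (3.17) and the Poincaré inequality. Lemma III.6 proves the claim.

Let $\chi$ be a smooth cutoff, equal to $1$ on $[0,2]$ and to $0$ on $[3,\infty)$. We split $K'$ into two polymers with support $X'$.

The first is $\chi(\bar D/\sqrt s)K'$. Since $18\kappa\le\frac12$, its norm $[\,\cdot\,]$ is at most $w':=Cwe^{-s/2}$. We give it an empty core.

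The second is $(1-\chi(\bar D/\sqrt s))K'$. We give it the core $\Omega'$ and the function $D'=(\bar D-\sqrt s)_+/\eta$. Since $\nu(\bar D)\le\sqrt s$, the Poincaré inequality gives $\nu(D'^2)\le C$. Where $\bar D\ge2\sqrt s$, we have $\bar D\le2\eta D'$ and $D'^2\ge s/\eta^2$. There,
$$2\kappa\bar D^2\le\frac\kappa2D'^2\le\kappa D'^2-\frac{\kappa s}{2\eta^2}\le\kappa D'^2-c\kappa\lambda^j|\Omega'|.$$
The last constant $c$ is independent of $M$, and we fix $\lambda\le c\kappa$. The second polymer then obeys the last bound in (3.22) at order $j+1$, again with weight $w'$.

If $j+1=J$, then $\Omega=\mathbb T$ and $\bar D=\nu(D)\le\sqrt s$. So the second polymer vanishes, and no cores remain.

The set $\Omega'$ is covered by $C|\Omega'|/|B(0,r_{j+1})|$ balls of radius $3r_{j+1}$. By (3.21),
$$\mathsf d(X')\le\sum\mathsf d(X_i)+CM^{1-j/4}|A|\le\sum\mathsf d(X_i)+s/4.$$
Also $|X'|\le\sum\mathsf v_i$, with $\mathsf v_i=|X_i|+CM|A_i|$, and $CM\tau_j\le\lambda^j/4$. Apply Lemma III.7 with $\tau=\tau_j/2$. For the new collection it gives
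$$\sup_z\sum_{X'\ni z}w'e^{\mathsf d(X')+\tau_j|X'|/2}\le C\tau_j^{-4}M^{-2j}\le M^{-1.8j}.\tag{3.25}$$

**From $j$ to $j+1$: the new action.** Call a polymer of this collection *small* if $|X|<\min(r_{j+1},L/10)$. Small polymers have no core and no mark. Write
$$1=\prod_{\rm small}(1+K)\prod_{\rm small}(1+\check K),\qquad\check K=-\frac K{1+K}.$$
We absorb the first product into the measure. This adds to $W$ a term of range $r_{j+1}$ and of norm at most $M^{-j}$. By (3.20), the new measure $\nu'$ satisfies
$$\nu'(D'^2)\le C+CM^{-2j}|\Omega'|\le\lambda^{j+1}|\Omega'|.$$

Expand the second product and multiply it by $\Xi$. In each term, group the factors into components under intersection of supports. These components are the polymers of order $j+1$, and they inherit (3.22). There are three kinds.

- Components with at least two factors contribute at most $C\tau_j^{-8}M^{-3.6j}$ to (3.23). This follows from (3.25) and Lemma III.7 with $\tau=\tau_j/4$.
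- A single small $K$ and the corresponding single $\check K$ have the same support. We combine them into one polymer with activity $K^2/(1+K)$. These contribute at most $CM^{-3.6j}$.
- Every other single polymer has $|X|\ge cM^{j/12}$. Since $\tau_{j+1}\le\tau_j/8$, these contribute at most $\exp(-c\tau_jM^{j/12})\le\exp(-cM^{j/20})$.

For large $M$, the total is less than $M^{-2(j+1)}$ for every $j\ge100$. This completes the induction. ∎

### H. Counting momentum

From now on $S$ and $\nu$ belong to the system of order $J$. We write $\nabla_z$ for the gradient along $\mathcal V_z$.

**Lemma III.8.** *Let $\psi>0$ be a function on $\mathbb Z_T$ with $\sum_t1/\psi(t)\le C$. If $G$ is gauge invariant and has momentum $P$, then*
$$\mathcal E(G):=\sum_z\psi(z_0)\,\nu(|\nabla_zG|^2)\ge c\langle P\rangle\,\nu(|G|^2).$$

*Proof.* Decompose $G$ into characters of the torus $\ker\Sigma/\mathcal Z$. The decomposition is orthogonal for both sides of the inequality, and only characters trivial on gauge transformations occur.

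For a nontrivial character, one of the six elements $\beta$ of Lemma III.3(c) gives $\partial_\beta G=2\pi ikG$ with a nonzero integer $k$. The Schwarz inequality then gives $\nu(|G|^2)\le C\mathcal E(G)$.

It remains to treat functions of $y$. For these, $\mathcal E(G)=\nu((\nabla G,\mathsf M\nabla G))$, where $\mathsf M=\Sigma\psi\Sigma^*$ is positive definite on $\mathcal V$ and commutes with spatial translations. Choose an orthonormal basis $(g_i)$ of $\mathcal V\otimes\mathbb C$ with $\mathsf Mg_i=m_ig_i$ and momenta $k_i$. By Lemma III.3(b) and the Schwarz inequality,
$$m_i\ge c\langle k_i\rangle.$$

Let $\mathcal L$ be the operator of the form $\mathcal E$. It has discrete spectrum, since $S$ is uniformly convex in finite dimension. Let $e(P)$ be its lowest eigenvalue at momentum $P$, and let $G$ be an eigenfunction with $\langle P\rangle\ne0$. The function $G_i=m_i^{1/2}\partial_{g_i}G$ has momentum $P-k_i$. Bochner's identity and $S''\ge c$ give
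$$e(P)\sum_i\|G_i\|^2=\|\mathcal LG\|^2\ge\sum_i\big(\mathcal E(G_i)+cm_i\|G_i\|^2\big).$$
Hence $e(P)\ge e(P-k_i)+cm_i$ for some $i$.

Repeat the argument with $P-k_i$ in place of $P$. The eigenvalue decreases strictly at each step, so we reach momentum zero after finitely many steps. The momenta removed along the way add up to $P$ modulo $2\pi\mathbb Z^3$. By the triangle inequality, $e(P)\ge c\langle P\rangle$. ∎

### I. Decay in imaginary time

Let $|z_0|\in[0,T/2]$ be the distance to $0$ in $\mathbb Z_T$, and put $\Omega_t=\{|z_0|<t\}$. Let $\mathcal E_t$ be the form of Lemma III.8 with $\psi(z_0)=\exp\big(\frac18\big||z_0|-t\big|\big)$.

**Lemma III.9.** *There is a constant $C_1$ such that $\mathcal N_t(G)^2=\nu(|G|^2)+\mathcal E_t(G)/C_1$ has the following property. If $G$ is gauge invariant, has momentum $P$ and is supported outside $\Omega_t$, then*
$$\mathcal N_{t+1}(E_{\Omega_{t+1}}G)\le e^{-c\langle P\rangle}\mathcal N_t(G).$$

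*Proof.* Put $\Omega=\Omega_{t+1}$ and $G'=E_\Omega G$. For $\beta\in\mathcal B_{\Omega^c}$,
$$\partial_\beta G'=E_\Omega\,\partial_\beta G-\operatorname{Cov}_\Omega(G,\partial_\beta S).$$
The Poincaré inequality, the finite range of $Q$ and (3.17) give
$$\operatorname{Var}_\Omega(\partial_\beta S)\le C\sum_ze^{-\operatorname{dist}(z,\Omega)/8}\|\beta_z\|^2.$$
Let $\mathcal D=\nu(\operatorname{Var}_\Omega G)=\nu(|G|^2)-\nu(|G'|^2)$. By duality,
$$\mathcal E_{t+1}(G')^{1/2}\le e^{-1/16}\mathcal E_t(G)^{1/2}+C\mathcal D^{1/2}.$$
Hence $\mathcal E_{t+1}(G')\le e^{-1/16}\mathcal E_t(G)+C_1\mathcal D$ for a suitable $C_1$. It follows that
$$\mathcal N_{t+1}(G')^2\le\mathcal N_t(G)^2-c\,\mathcal E_t(G).$$
By Lemma III.8, $\mathcal E_t(G)\ge c\langle P\rangle\mathcal N_t(G)^2$, and the claim follows. ∎

*Proof of Proposition III.1.* We use (3.24) with $j=J$. All activities are bounded, and their sum over the whole torus satisfies
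$$\sum e^{\mathsf d(X)}\sup[K]\le|\mathbb T|M^{-2J}\le M^{-J}.$$
In particular, $\nu(\Xi)\ge\frac12$ at $\zeta=0$.

Each support projects under $z\mapsto|z_0|$ onto an interval of at most $\mathsf d(X)$ points. In each term of $\Xi$, group the polymers into components under overlap of these intervals. Let $\mathcal K_I$ be the sum over the components whose projection is exactly $I$, where we keep the different marks separate. Then
$$\Xi=\sum_{I_1<\dots<I_n}\mathcal K_{I_1}\cdots\mathcal K_{I_n},\qquad\sum_Ie^{|I|}\sup[\mathcal K_I]\le2M^{-J}.\tag{3.26}$$
The unmarked $\mathcal K_I$ have momentum zero. Those marked by $\zeta_1$ alone have momentum $P$.

Consider the coefficient of $\zeta_1\zeta_2$. If one interval carries both marks, it is all of $[0,T/2]$, and its contribution is at most $e^{-T/2}$. Otherwise $I_1\ni0$ carries $\zeta_1$, and $I_n\ni T/2$ carries $\zeta_2$.

In the second case, start with $G=\mathcal K_{I_1}$ and apply $E_{\Omega_1},E_{\Omega_2},\dots$ in turn. When $t$ reaches $\min I_i$, multiply by $\mathcal K_{I_i}$. These operations preserve the expectation of the full product, because the factors not yet used are supported outside $\Omega_t$. Until the last factor enters, $G$ is gauge invariant and has momentum $P$. For $t=\min I$, the product rule gives
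$$\mathcal N_t(\mathcal K_IG)\le Ce^{|I|/16}\sup[\mathcal K_I]\,\mathcal N_t(G).$$
Lemma III.9 therefore yields
$$|\nu(\mathcal K_{I_1}\cdots\mathcal K_{I_n})|\le e^{-c\langle P\rangle(T/2-|I_n|)}\prod_iCe^{|I_i|/16}\sup[\mathcal K_{I_i}].$$
We may assume $c\langle P\rangle\le\frac12$. By (3.26), the sum over all choices of intervals is at most $Ce^{-c\langle P\rangle T/2}$. Undoing the rescaling of $\zeta$ costs a factor $e^{CL^3}$. This proves Proposition III.1, and with it Theorem 1. ∎
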